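\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\End}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
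\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Ulrich sheaves on canonical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 Mathematics Subject Classification}: 14J60, 14J29, 13C14.
{\it Key words}: Ulrich sheaves, surfaces of general type, canonical embedding, Frobenius morphism, Cohen-Macaulay modules.}

\begin{abstract}
An Ulrich sheaf on a projective variety is a sheaf whose direct image under a finite linear projection is trivial. Eisenbud and Schreyer asked whether such sheaves always exist, and Anghel found surfaces of general type that have none. We prove that a complex projective surface of general type, with arbitrary singularities, supports an Ulrich sheaf whenever its degree is at least the number $K^2$ of its minimal model. In particular, every canonically embedded smooth surface carries an Ulrich bundle. The sheaves are obtained by modifying a Frobenius direct image at finitely many points and lifting the result to characteristic zero.
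\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subseteq\PP^N$ be a complex projective variety. A nonzero coherent sheaf on $X$ is called an Ulrich sheaf if its direct image under a finite linear projection $X\to\PP^{\dim X}$ is a trivial vector bundle. Equivalently, its module of twisted sections is a maximal Cohen-Macaulay module over the coordinate ring of $X$ with a linear resolution over the polynomial ring. If $X$ is smooth, such a sheaf is locally free. Eisenbud and Schreyer \cite{ESW} asked whether every $X$ supports an Ulrich sheaf.

Positive answers are known for several classes of varieties. For curves see \cite{ESW}, and for complete intersections see \cite{HUB}. For minimal surfaces of Kodaira dimension zero see e.g., \cite{Bea,Fae}. Coskun and Huizenga \cite{CoHu} treated all sufficiently high multiples of a polarization on a smooth surface. In positive characteristic, Pine \cite{Pin} proved that every polarized smooth surface carries an Ulrich bundle.

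Over $\CC$ the answer is negative in general. Bogomolov's inequality forces the degree of a smooth surface with an Ulrich bundle to be at least $K^2-8\chi(\OO)$, as Beauville observed for Picard number one. Anghel \cite{Ang1} constructed surfaces of general type that violate this bound. So the problem is now to decide which embeddings of a surface of general type have an Ulrich sheaf, and the first embedding to consider is the canonical one. The closest earlier result is due to Casnati \cite{Cas}. He constructed Ulrich bundles of rank two on regular surfaces embedded by $mK$ with $m\geq3$. His criterion requires a non-special hyperplane class $H$ with $h^0(2K-H)=0$, which excludes $m=1$ and $m=2$.

We show that a surface of general type supports an Ulrich sheaf as soon as
$$\deg X\geq K^2,$$
where $K^2$ is computed on the minimal model. Nothing is assumed about the singularities, the irregularity or the speciality of the embedding. This settles the question for canonical and bicanonical surfaces.

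Our construction starts from a Frobenius direct image, as does the construction of Cohen-Macaulay modules by Hartshorne and by Peskine and Szpiro, see \cite{Hoc}. We modify it at points and then deform it, a technique of Artamkin \cite{Art} that was applied to Ulrich bundles in \cite{Fae,CoHu,Cas}. The main difficulty is to return to characteristic zero, since the modified sheaf may be obstructed. We find a smooth point on the quadratic cone defined by its obstructions. This comes down to two interpolation problems for symbols of differential operators.

The paper has three sections. Section 1 sets up the reduction modulo $p$ and gives a lifting lemma. In Section 2, Proposition \ref{crit} reduces the existence of an Ulrich sheaf to linear algebra, Lemmas \ref{points} and \ref{arcs} solve the interpolation problems, and Theorem \ref{main} is the main result. Section 3 contains the applications to canonical surfaces, to surfaces of small sectional genus and to Cohen-Macaulay modules.

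\section{Preliminaries}

\subsection{Ulrich sheaves and desingularizations}

Throughout, $X\subseteq\PP^N$ is an integral complex surface of degree $d$, and $\psi:S\to X$ is a desingularization. We assume that $S$ is of general type. We let $H$ be the pullback of the hyperplane class and $K_0$ be the pullback of the canonical class of the minimal model. We put $v=K_0^2$. A sheaf is called \emph{acyclic} if all its cohomology groups vanish, including $H^0$.

\begin{lemma}\label{ulrich}
Let $E$ be a coherent sheaf of positive rank on $S$. If $E$ and $E(-H)$ are acyclic, then $\psi_*E(H)$ is an Ulrich sheaf on $X$.
\end{lemma}

\begin{proof}
Let $g:S\to\PP^2$ be the composition of $\psi$ with a finite linear projection. The complex $Rg_*E(H)$ is right orthogonal to $\OO(1)$ and $\OO(2)$. Since $\OO,\OO(1),\OO(2)$ is a full exceptional collection \cite{Bei}, this complex is a direct sum of shifts of $\OO$. Hence $g_*E(H)$ is a trivial bundle, and its rank is positive.
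\end{proof}

The next lemma takes care of the singularities of $X$. If $X$ is smooth and $S=X$, one can take $G=\OO_S$.

\begin{lemma}\label{theta}
Let $f:S\to\overline X$ be the induced morphism to the normalization of $X$. There is a nonzero vector bundle $G$ on $S$ such that
$$R^1f_*G=0\quad\mbox{and}\quad R^1f_*(G^\vee\otimes\omega_S)=0.$$
\end{lemma}

\begin{proof}
Let $R$ be the complete local ring of $\overline X$ at a point over which $f$ is not an isomorphism. Put $\widehat S=S\times_{\overline X}\Spec R$, and choose a nonzero element $t$ of the maximal ideal of $R$. Let $\nu:S'\to\widehat S$ be the normalization in the field generated by a root $\tau=t^{1/m}$, where $m$ is divisible by all multiplicities of the divisor of $t$ on $\widehat S$. The morphism $\nu$ is finite and flat. By Abhyankar's lemma the divisor $D$ of $\tau$ is reduced. It contains the support $Z'$ of the closed fiber.

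For a line bundle $L$ on $S'$, the space $H^0_{Z'}(L|_D)$ is finite dimensional. Among the $L$ with $H^1(L|_D)=0$, choose one for which this dimension is minimal. We claim that it is zero. Otherwise some section supported on $Z'$ is nonzero at a closed point $z\in Z'$ where $D$ is regular. As $R$ is henselian, there is a Cartier divisor $\Gamma$ on $S'$ with $\Gamma\cap D=z$. Then $L(-\Gamma)$ contradicts the minimality.

Consider the sequence $0\to L\xrightarrow{\tau}L\to L|_D\to0$. Multiplication by $\tau$ is surjective on $H^1(L)$, so this module vanishes by Nakayama's lemma. It is injective on the $\tau$-power torsion module $H^1_{Z'}(L)$, which therefore vanishes as well. By duality with supports \cite[p.~188]{Lip}, the last module is Matlis dual to $H^1(\widehat S,(\nu_*L)^\vee\otimes\omega_S)$. Thus the bundle $\nu_*L\oplus((\nu_*L)^\vee\otimes\omega_S)$ has no $H^1$.

Let $Z$ be the union of the one dimensional scheme-theoretic fibers of $f$. We restrict the above bundles to these fibers and take direct sums to make the ranks equal. This gives a bundle $G_Z$ on $Z$, of some rank $2g>0$, with
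$$H^1(Z,G_Z)=0,\qquad G_Z^\vee\otimes\omega_S\simeq G_Z,\qquad \det G_Z\simeq\omega_S^g|_Z.$$
For a sufficiently ample divisor $B$, the bundle $G_Z(B)$ is generated by $2g+1$ sections. Hence it is the cokernel of a subbundle $M^{-1}|_Z\to\OO_Z^{2g+1}$, where $M=\omega_S^g(2gB)$. We may assume that $\mathcal I_Z\otimes M$ is globally generated and has no $H^1$. Then the $2g+1\geq3$ sections of $M|_Z$ extend to sections of $M$ without common zeros. So $G_Z$ extends to a vector bundle $G$ on $S$. The fibers of $f$ have dimension at most one, so $R^1f_*$ is right exact, and both vanishings follow from $H^1(Z,G_Z)=0$ by Nakayama's lemma.
\end{proof}

\subsection{Reduction modulo $p$}\label{red}

We fix the following data on $S$.

\begin{enumerate}[$(a)$]
\item The bundle $W_0=G\oplus(G^\vee\otimes\omega_S(H))$, with $G$ as in Lemma \ref{theta}. Its rank $w$ is even. Replacing $G$ by a direct sum of copies, we assume that $w\geq100$.
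\item An effective very ample divisor $A$, together with \'etale coordinates $x,y$ and trivializations of $W_0$ and $\OO(H)$ on $S\setminus A$.
\item An even integer $\ell\geq10^4$ and a smooth connected curve $C\in|\ell K_0|$ that moves in its linear system, with a point $o\in C$ such that
\begin{equation}\label{ample}
\Omega_S|_C\otimes\OO_C\big(-(\ell v/2-1)o\big)\quad\mbox{is ample.}
\end{equation}
\end{enumerate}

To obtain $(c)$, recall that the reflexive cotangent sheaf of the canonical model is slope semistable with respect to the canonical class \cite{Eno,Gue}. By Flenner's restriction theorem \cite{Fle}, the bundle $\Omega_S|_C$ is semistable for $\ell\gg0$ and general $C\in|\ell K_0|$. Its slope is $\ell v/2$. A semistable bundle of positive degree on a complex curve is ample \cite{Har71}, which gives \eqref{ample}.

We spread out $f:S\to\overline X$ and these data over a finitely generated subring of $\CC$. After localizing this ring, the listed properties hold in every fiber, and the finite type group scheme $\Pic^\tau$ is smooth. By Lemma \ref{theta} and Serre vanishing, we may also assume that $W_0(mH)$ has no higher cohomology in any fiber once $m$ exceeds a fixed bound. By Cassels' theorem \cite{Cass}, our ring embeds in $\ZZ_p$ for infinitely many primes $p$.

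\begin{notation}\label{not}
We let $p$ be a sufficiently large prime of this kind. All $O$-estimates refer to $p\to\infty$, with constants depending only on the data above. We let $k=\overline{\FF}_p$, and we denote by $\Lambda$ its ring of Witt vectors. Base change gives a smooth projective $\Lambda$-scheme $\YY$ with closed fiber $Y$. We keep the names $H,A,C,W_0$ on $Y$, and we write $\omega=\omega_Y$ and $Y^\circ=Y\setminus A$. On $Y^\circ$ we trivialize $\omega$ by $dx\wedge dy$.

Since $Y$ is defined over $\FF_p$, it has a $k$-linear Frobenius endomorphism $F$. We put
$$W=W_0\big(\tfrac{p-1}{2}H\big),\qquad V=F_*W,\qquad n=h^0(V),\qquad q=\frac{vp^2}{8}.$$
\end{notation}

The bundle $V$ has rank $wp^2$ and no higher cohomology. By Riemann-Roch,
\begin{equation}\label{count}
n=\frac{wdp^2}{8}+O(p).
\end{equation}
We have $W^\vee\otimes\omega(pH)\simeq W$, so duality for $F$ gives $V^\vee\otimes\omega(H)\simeq V$. Hence $V(-H)$ has cohomology only in degree $2$, and
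$$H^2(V(-H))=\Hom(V,\omega(H))^*$$
has dimension $n$. It also follows that $\det V$ differs from $\omega(H)^{wp^2/2}$ by a $2$-torsion line bundle.

\subsection{Lifting obstructed sheaves}

For a coherent sheaf $E$ on $Y$ we let $\Ext^2_0(E,E)$ be the kernel of the trace $\Ext^2(E,E)\to H^2(\OO_Y)$. Under Serre duality it is the annihilator of the image of $H^0(\omega)$ in $\Hom(E,E\otimes\omega)$. We write Yoneda products by juxtaposition. The trace is graded symmetric and $p$ is odd, so $\xi^2\in\Ext^2_0(E,E)$ for all $\xi\in\Ext^1(E,E)$.

We let $\Lambda'=\Lambda[t]/(t^3-p)$. This is a complete discrete valuation ring with $\Lambda'/t^2=k[t]/t^2$.

\begin{lemma}\label{lift}
Let $E$ be a coherent sheaf on $Y$ with $\det E\simeq\det V$. Let $\xi\in\Ext^1(E,E)$ satisfy $\xi^2=0$, and assume that the map
$$\Ext^1(E,E)\to\Ext^2_0(E,E),\qquad\eta\mapsto\xi\eta+\eta\xi$$
is surjective. Then the first order deformation $\xi$ extends to a coherent sheaf $\EE$ on $\YY_{\Lambda'}$ that is flat over $\Lambda'$.
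\end{lemma}

\begin{proof}
The deformations of $E$ over Artinian local $\Lambda$-algebras have obstructions in $\Ext^2(E,E)$. The trace of an obstruction is the obstruction to deforming the determinant \cite{LiOl}. The latter vanishes, because $\Pic^\tau$ is smooth over $\Lambda$ and $\det V$ is a torsion twist of a line bundle defined on $\YY$. So all obstructions lie in $\Ext^2_0(E,E)$.

Let $T/J$ be a hull of the deformation functor \cite{Sch}. Here $T=\Lambda[[\mathbf x]]$, where $\mathbf x$ is a system of coordinates on $\Ext^1(E,E)$, and $J\subseteq(p)+(\mathbf x)^2$. Let $\nn$ be the maximal ideal of $T$. The obstruction of the versal family is a surjection $\Ext^2_0(E,E)^*\to J/\nn J$, cf.\ \cite[Th.~11.1]{Har10}. We lift the images of a basis to generators $\Theta_1,\dots,\Theta_r$ of $J$.

For a tangent vector $\zeta$, apply the functoriality of obstructions to the map $T\to k[t]/t^3$, $\mathbf x\mapsto t\zeta$. It shows that the quadratic parts of the $\Theta_i$ modulo $p$ are the coordinates of the obstruction to extending $\zeta$ to second order. This obstruction is the Yoneda square $\zeta^2$, up to a sign convention.

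Since $p=t^3$ in $\Lambda'$, the series $t^{-2}\Theta_i(t\mathbf x)$ are restricted power series over $\Lambda'$, and modulo $t$ they are these quadratic forms. By assumption the forms vanish at $\xi$ and have independent differentials there. Hensel's lemma gives a common zero congruent to $\xi$ modulo $t$. We obtain a local homomorphism $T/J\to\Lambda'$ that induces $\xi$ modulo $t^2$. The resulting formal deformation is algebraizable by Grothendieck's existence theorem.
\end{proof}

\section{Existence of Ulrich sheaves}

In this section we modify $V$ at $n$ points in such a way that Lemma \ref{lift} applies and both groups $H^0(V)$ and $H^2(V(-H))$ disappear.

\subsection{Marked bundles}

\begin{definition}
A \emph{Higgs field} is an element $\phi\in\Hom(V,V\otimes\omega)$. It is \emph{scalar} if it is multiplication by a section of $\omega$. A \emph{marking} at a point $P\in Y^\circ$ is a pair $(a,b)\in V(P)^*\times V(P)$, where $V(P)$ is the fiber. We say that $\phi$ \emph{preserves} the marking if there is an eigenvalue $c\in k$ such that
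$$a\,\phi(P)=c\,a\quad\mbox{and}\quad\phi(P)\,b=c\,b.$$
We usually omit $P$ from these formulas.
\end{definition}

By evaluation at $P$, the covector $a$ defines a linear form on $H^0(V)$, and the vector $b$ defines a linear form on $\Hom(V,\omega(H))$.

\begin{proposition}\label{crit}
Let $(a_j,b_j)$, $1\leq j\leq n$, be markings at distinct points $P_j$. Assume that the following hold.
\begin{enumerate}[$(i)$]
\item The $a_j$ give a basis of $H^0(V)^*$, and the $b_j$ give a basis of $\Hom(V,\omega(H))^*$.
\item Every Higgs field that preserves all the markings is scalar.
\item We have $a_jb_j=0$ for all $j$, and $\sum_ja_j\phi b_j=0$ for every Higgs field $\phi$.
\end{enumerate}
Then $X$ supports an Ulrich sheaf.
\end{proposition}

\begin{proof}
Let $Q=\bigoplus_jk(P_j)$. The $a_j$ define an exact sequence
$$0\to E\xrightarrow{\ \iota\ }V\xrightarrow{\ a\ }Q\to0,$$
whose class we denote by $\delta\in\Ext^1(Q,E)$. By $(i)$ the sheaf $E$ is acyclic. The only cohomology groups of $E(-H)$ are
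$$H^1(E(-H))\simeq H^0(Q)\quad\mbox{and}\quad H^2(E(-H))\simeq H^2(V(-H)).$$

By Serre duality the $b_j$ define an element $b$ of $\Ext^2(Q,V)=\Hom(V,Q\otimes\omega)^*$. Condition $(iii)$ says that $ab=0$ in $\Ext^2(Q,Q)$ and $ba=0$ in $\Ext^2(V,V)$. From $ba=0$ we get $b=\beta\delta$ for some $\beta\in\Ext^1(E,V)$. Composition with $\delta$ embeds $\Ext^1(E,Q)$ in $\Ext^2(Q,Q)$, because $\Ext^1(V,Q)=0$. Hence $ab=0$ implies $a\beta=0$, and so $\beta=\iota\xi$ for some $\xi\in\Ext^1(E,E)$. Thus
\begin{equation}\label{bxi}
\iota\xi\delta=b.
\end{equation}

For $a'\in\Hom(V,Q)$ put $\eta=\delta a'\iota\in\Ext^1(E,E)$. Since $\iota\delta=0$, we have $\iota\eta=0$ and $\eta^2=0$. The elements of $\Hom(E,E\otimes\omega)$ are the Higgs fields $\phi$ with $a_j\phi=c_ja_j$ for some constants $c_j$. Such a field induces the map $c=(c_j)$ on $Q$, and $\phi\delta=\delta c$. We identify $H^2(\omega)$ with $k$. The graded symmetry of the trace and \eqref{bxi} give
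$$\tr\big(\phi(\xi\eta+\eta\xi)\big)=\tr(a'\phi b)-\tr(ca'b)=\sum_ja'_j(\phi-c_j)b_j.$$
By $(ii)$ this vanishes for all $a'$ only if $\phi$ is scalar. So the classes $\xi\eta+\eta\xi$ fill out $\Ext^2_0(E,E)$. This holds for any $\xi$ satisfying \eqref{bxi}.

Choose $a'$ such that $\xi\eta+\eta\xi=-\xi^2$, and replace $\xi$ by $\xi+\eta$. Then $\xi^2=0$ and \eqref{bxi} still holds. Therefore Lemma \ref{lift} applies and provides a sheaf $\EE$. Its generic fiber has rank $wp^2$, and it is acyclic by semicontinuity.

The cohomology of $\EE(-H)$ is computed by a complex $\Lambda'^{\,n}\xrightarrow{t\theta}\Lambda'^{\,n}$ in degrees $1$ and $2$. Modulo $t$ the matrix $\theta$ is the map
$$\xi:H^1(E(-H))\to H^2(E(-H)).$$
By \eqref{bxi} this map sends the standard basis of $H^0(Q)$ to the forms $b_j$ on $\Hom(V,\omega(H))$. It is bijective by $(i)$. Hence the generic fiber of $\EE(-H)$ is acyclic too.

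Finally, the fraction field of $\Lambda'$ has the cardinality of the continuum. So it embeds in $\CC$ over the finitely generated ring of \S\ref{red}. By base change we obtain a sheaf on $S$ to which Lemma \ref{ulrich} applies.
\end{proof}

\subsection{Symbols of Higgs fields}

A Higgs field is the same as an $\OO_Y^p$-linear map $W\to W\otimes\omega^p$. In particular it is a differential operator. On $Y^\circ$ it has a unique expression
$$\phi=\sum_{0\leq\nu_1,\nu_2<p}g_\nu\,\partial_x^{\nu_1}\partial_y^{\nu_2},$$
where the $g_\nu$ are $w\times w$ matrices of regular functions. The order of $\phi\neq0$ is the largest $i=\nu_1+\nu_2$ with $g_\nu\neq0$. Its symbol $\sigma$ is a nonzero global section of $\End(W_0)\otimes(\Sym^i\Omega_Y)^\vee\otimes\omega^p$, given on $Y^\circ$ by $\sigma(dx^{\nu_1}dy^{\nu_2})=\nu_1!\,\nu_2!\,g_\nu$. The matrix entries $\sigma_{\kappa\lambda}$ belong to
$$\Sigma_i=H^0\big(Y,(\Sym^i\Omega_Y)^\vee\otimes\omega^p(e_0A)\big),$$
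where $e_0$ depends only on the trivialization of $W_0$. There is also an integer $e$, independent of $p$, such that for $0\leq i\leq2p-2$ the coefficients of the elements of $\Sigma_i$, and their first derivatives, lie in
$$L=H^0(Y,\OO_Y(epA)).$$

Our first interpolation lemma is proved by placing points on curves, as in the Horace method \cite{Hir}.

\begin{lemma}\label{points}
Let $1\leq i\leq2p-2$. The elements of $\Sigma_i$ that vanish at $m$ general points of $Y$ form a space of dimension at most
$$(i+1)\max\Big\{0,\ q\Big(\big(2-\tfrac ip\big)^2+0.002\Big)-m\Big\}.$$
\end{lemma}

\begin{proof}
Ampleness is an open condition. So a general $C'\in|C|$ is smooth and connected and satisfies \eqref{ample}. Symmetric powers of ample bundles are ample, also in characteristic $p$ \cite{Bar}. Hence every quotient line bundle of $\Sym^i\Omega_Y|_{C'}$ has degree at least $i(\ell v/2-1)$. Let $\mathcal G$ be the bundle of rank $i+1$ whose sections form $\Sigma_i$. Then every line subbundle of $\mathcal G|_{C'}$ has degree at most
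$$D=(p-i/2)\ell v+i+e_0A\cdot C.$$

Choose distinct general curves $C_j\in|C|$ for $0\leq j\leq D/C^2$. On $C_j$ choose $D-jC^2+1$ points not lying on the other chosen curves. Let $\sigma\in\Sigma_i$ vanish at all these points. If $\sigma$ vanishes on $C_0,\dots,C_{j-1}$, then it is a section of $\mathcal G(-jC)$. A nonzero section of $\mathcal G(-jC)|_{C_j}$ has at most $D-jC^2$ zeros, so $\sigma$ vanishes on $C_j$. By induction $\sigma$ is a section of $\mathcal G(-jC)$ for some $j>D/C^2$. It then vanishes on a general member of $|C|$, and so $\sigma=0$.

Since $C^2=\ell^2v$ and $\ell\geq10^4$, the number of points we used is
$$\frac{D^2}{2C^2}+O(p)=q\Big(2-\frac ip+\frac{2i}{p\ell v}\Big)^2+O(p)\leq q\Big(\big(2-\tfrac ip\big)^2+0.002\Big).$$
Omitting a point raises the dimension of the space of solutions by at most $i+1$. The lemma follows by semicontinuity.
\end{proof}

For small $i$, a point imposes few conditions on $\Sigma_i$. In this range we also use arcs. For $z\in Y^\circ$ we write $\bar x=x-x(z)$ and $\bar y=y-y(z)$, and we let
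$$R_z=\OO_{Y,z}/(\bar x^p,\bar y^p)=k[\bar x,\bar y]/(\bar x^p,\bar y^p).$$

\begin{definition}
An \emph{arc} is a pair $(z,h)$, where $z\in Y^\circ$ and $h\in\bar x\,k[\bar x]$ has degree less than $p$. Let $y_1$ be a new variable. The restriction of $f\in\OO(Y^\circ)[y_1]$ to the arc is the element of $k[\bar x]/(\bar x^p)$ obtained by substituting $\bar y=h(\bar x)$ and $y_1=h'(\bar x)$. We say that $f$ \emph{vanishes along} the arc if its restriction is divisible by $\bar x^{p-1}$.
\end{definition}

In characteristic zero, general curvilinear schemes impose independent conditions on any linear system \cite{CiMi}. We need the following version for arcs, in characteristic $p$.

\begin{lemma}\label{arcs}
Let $U$ be a vector space of polynomials in $y_1$ of degree less than $p$ with coefficients in $L$. Then no nonzero element of $U$ vanishes along $m$ general arcs, provided that
$$m\geq\frac{\dim U}{p-1}+e_1p+1,\quad\mbox{where}\quad e_1=(e+1)^2A^2.$$
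\end{lemma}

\begin{proof}
A general arc imposes at least one condition on any $U\neq0$. So it suffices to show that it imposes $p-1$ independent conditions whenever $\dim U\geq e_1p$.

Let $\mathcal K=k(Y)(y_1,y_2,\dots)$, with independent variables $y_j$. Put $\partial_0=\partial_y$ and $\partial_j=\partial/\partial y_j$ for $j\geq1$, and consider the total derivative
$$\Delta=\partial_x+\sum_{j\geq0}y_{j+1}\partial_j.$$
Write $h=\sum_{j=1}^{p-1}y_j\bar x^j/j!$. For $l\leq p-2$, the $l$-th derivative at $0$ of the restriction of $f$ is the value of $\Delta^lf$ at $(z,y_1,\dots,y_{p-1})$. We regard differential operators as elements of the $\mathcal K$-vector space $\Hom_k(U,\mathcal K)$, on which derivations act by composition. If $\Delta^0,\dots,\Delta^{p-2}$ are linearly independent there, we are done.

Otherwise there is a relation
\begin{equation}\label{wronski}
\Delta^\rho=\sum_{l<\rho}c_l\Delta^l,\quad\mbox{with}\quad c_l\in\mathcal K\quad\mbox{and}\quad1\leq\rho\leq p-2.
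\end{equation}
The span $M$ of $\Delta^0,\dots,\Delta^{\rho-1}$ is then stable under $\Delta$. We have $[\partial_0,\Delta]=0$ and $[\partial_j,\Delta]=\partial_{j-1}$ for $j\geq1$, and $\partial_j$ kills $U$ for $j\geq2$. Hence, on $U$,
\begin{equation}\label{comm}
\partial_j\Delta^l=\binom lj\Delta^{l-j}\partial_0+\binom l{j-1}\Delta^{l-j+1}\partial_1.
\end{equation}
Applying $\partial_{\rho+1}$ to \eqref{wronski} gives $\partial_1\in M$. Applying $\partial_\rho$ then gives $\partial_0+\rho\Delta\partial_1\in M$, so that $\partial_0\in M$. By \eqref{comm}, the space $M$ is stable under every $\partial_j$, and therefore also under $\partial_x$. So it contains all monomials in $\partial_x,\partial_y,\partial_1$.

Evaluate the monomials with exponents less than $p$ at a point $z\in Y^\circ$ and at $y_1=0$. The resulting linear forms on $U$ span a space of dimension at most $\rho$. Thus the polynomials in $U$ whose coefficients all vanish in $R_z$ form a subspace of codimension at most $\rho$.

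Now let $z$ run over the $e_1$ base points of a general pencil in $|(e+1)A|$. A nonzero element of $L$ cannot have multiplicity at least $p$ at all of them, because
$$epA\cdot(e+1)A<pe_1.$$
It follows that $\dim U\leq e_1\rho<e_1p$, as required.
\end{proof}

\subsection{Choice of the markings}

The fiber of $V$ at $F(z)$ is $R_z^w$. We use two kinds of markings at this point. In both, $a$ is given by a row vector $\alpha\in k^w$ through the formula
$$a(f)=\alpha f(z).$$
A marking \emph{of the first kind} has
$$b=(\bar x\bar y)^{p-1}\gamma,\quad\mbox{with}\quad\gamma\in k^w.$$
A marking \emph{of the second kind} depends also on an arc $(z,h)$, and has
$$b=(\bar y-h(\bar x))^{p-1}\gamma,\quad\mbox{with}\quad\gamma\in\big(k[\bar x]/(\bar x^p)\big)^w.$$
Each kind is parametrized by an irreducible variety, and the first kind is a special case of the second. We always have $ab=0$.

We denote by $\ee_1,\dots,\ee_w$ the standard basis of $k^w$. For $i<p$ we identify an element $\sigma\in\Sigma_i$ with the polynomial $\sigma((dy-y_1dx)^i)$ in $y_1$. This identification is injective.

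\begin{lemma}\label{local}
Let $\phi$ be a Higgs field of order $i$ with symbol $\sigma$.
\begin{enumerate}[$(i)$]
\item For a marking of the first kind, $a\phi b=\alpha\,g_{(p-1,p-1)}(z)\,\gamma$. For a marking of the second kind, $a\phi b=0$ if $i\leq p-2$.
\item If $i\geq1$ and $\phi$ preserves a marking of either kind, then $\alpha\sigma(z)=0$. For the first kind we also have $\sigma(z)\gamma=0$.
\item Let $\phi$ preserve a marking of the second kind with $\gamma=\ee_\lambda$, with eigenvalue $c$. If $1\leq i<p$, then every entry $\sigma_{\kappa\lambda}$ vanishes along the arc. If $i=0$, then the restriction of $\sigma\ee_\lambda$ to the arc is the constant $c\,\ee_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first formula in $(i)$ holds since $((p-1)!)^2=1$ in $k$. The second holds since $b$ vanishes to order at least $p-1$ at $z$.

For $(ii)$, we evaluate the equality $a\phi=ca$ on monomials and get $\alpha g_\nu(z)=0$ for all $\nu\neq0$. For the first kind, the part of $\phi b$ of degree $2p-2-i$ is
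$$\sum_{\nu_1+\nu_2=i}\partial_x^{\nu_1}\partial_y^{\nu_2}\big((\bar x\bar y)^{p-1}\big)\,g_\nu(z)\gamma.$$
It vanishes if $\phi b=cb$. The derivatives in this sum are nonzero multiples of distinct monomials, so $\sigma(z)\gamma=0$.

For $(iii)$, let $u=\bar y-h(\bar x)$, so that $R_z=k[\bar x,u]/(\bar x^p,u^p)$. By the Leibniz rule,
$$\phi(u^{p-1}\ee_\lambda)\equiv\binom{p-1}{i}u^{p-1-i}\,\sigma(du^i)\,\ee_\lambda\pmod{u^{p-i}}.$$
The binomial coefficient equals $(-1)^i$, and $du=dy-h'dx$. We conclude by comparing with $cu^{p-1}\ee_\lambda$.
\end{proof}

We put
$$m_1=\lceil0.505\,q/w\rceil,\qquad m_2=\lceil0.49\,q/w\rceil,\qquad n_1=w^2m_1.$$
If $d\geq v$, then \eqref{count} gives $n\geq wq-O(p)$, and so
\begin{equation}\label{enough}
n\geq w^2(m_1+m_2).
\end{equation}
The hypothesis on the degree is used only here.

\begin{lemma}\label{general}
Assume that $d\geq v$. Consider $n$ general markings, of the first kind for $j\leq n_1$ and of the second kind for $j>n_1$. Then the following hold.
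\begin{enumerate}[$(a)$]
\item Every Higgs field that preserves the first $n_1$ markings has order at most $p-2$.
\item Conditions $(i)$ and $(ii)$ of Proposition \ref{crit} are satisfied.
\item There are nonzero constants $t_j$ such that $\sum_{j\leq n_1}t_j\,a_j\phi b_j=0$ for every Higgs field $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space of all collections of markings is irreducible, so each open condition can be checked on a special collection. We say that a marking has \emph{label} $(\kappa,\lambda)$ if $\alpha$ is the transpose of $\ee_\kappa$ and $\gamma=\ee_\lambda$. By \eqref{enough}, there is a collection in which each label is carried by $m_1$ markings of the first kind and by at least $m_2$ markings of the second kind, and every marking has a label. We take its points and arcs general, and we call it the labelled collection.

\smallskip
\emph{Proof of $(a)$.} By Lemma \ref{local}, it is enough to verify the following open condition. For $i\geq p-1$, no nonzero matrix $\sigma$ with entries in $\Sigma_i$ satisfies $\alpha_j\sigma(z_j)=0$ and $\sigma(z_j)\gamma_j=0$ for all $j\leq n_1$.

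For the labelled collection, these equations force $\sigma_{\kappa\lambda}$ to vanish at the points of all markings of the first kind with a label $(\kappa,*)$ or $(*,\lambda)$. Since $w\geq100$, the number of such points is
$$(2w-1)m_1\geq1.99\cdot0.505\,q>1.004\,q.$$
So $\sigma_{\kappa\lambda}=0$ by Lemma \ref{points}.

\smallskip
\emph{Proof of $(b)$.} The forms $f\mapsto\alpha f(z)$ span the dual of $H^0(V)=H^0(W)$. By duality for $F$, a nonzero element of $\Hom(V,\omega(H))$ is given on $Y^\circ$ by $f\mapsto\operatorname{Tr}(gf)$. Here $g$ is a nonzero row of functions and $\operatorname{Tr}$ is the Frobenius trace, which is nonzero on the socle of each $R_z$. Its value on a vector $b$ of the first kind is a nonzero multiple of $g(z)\gamma$. So these vectors span $\Hom(V,\omega(H))^*$. This gives condition $(i)$.

Condition $(ii)$ is open among the collections with all $a_j\neq0$. Indeed, it says that the linear map
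$$(\phi,c_1,\dots,c_n)\mapsto\big(a_j(\phi-c_j),\,(\phi-c_j)b_j\big)_j$$
has a kernel of the least possible dimension $h^0(\omega)$. We verify it for the labelled collection. Let $\phi\neq0$ preserve all its markings, and let $\phi$ have order $i$ and symbol $\sigma$. We have seen that $i\leq p-2$.

Suppose that $i\geq1$, and put $s=i/p$. Fix an entry $\sigma_{\kappa\lambda}$. It vanishes at the points used in the proof of $(a)$, and at the points of the markings of the second kind with a label $(\kappa,*)$. These are more than $1.494\,q$ general points. By Lemma \ref{points}, they define a subspace $U\subseteq\Sigma_i$ with
$$\frac{\dim U}{p-1}\leq q\,s\max\{0,(2-s)^2-1.49\}+O(p).$$
The function $s((2-s)^2-\frac32)=s^3-4s^2+\frac52s$ is decreasing on $[\frac12,1]$. On $[0,\frac12]$ it is at most $\frac52s-\frac72s^2\leq\frac{25}{56}<0.45$. Hence
$$\frac{\dim U}{p-1}\leq0.46\,q+O(p).$$

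By Lemma \ref{local}, the entry $\sigma_{\kappa\lambda}$ also vanishes along the arcs of the markings of the second kind with labels $(\kappa',\lambda)$, $\kappa'\neq\kappa$. These arcs are chosen independently of the points defining $U$, and their number is at least
$$(w-1)m_2\geq0.99\cdot0.49\,q>0.48\,q.$$
So $\sigma_{\kappa\lambda}=0$ by Lemma \ref{arcs}. We have imposed one nonempty open condition on the points and arcs for each triple $(i,\kappa,\lambda)$, and so all these conditions hold at once. Thus $\sigma=0$, a contradiction.

It remains to treat $i=0$, where $\phi=\sigma$ is a matrix of functions. We apply Lemma \ref{arcs} to the spaces $\Sigma_0$ and $\{\partial_xf+y_1\partial_yf:f\in\Sigma_0\}$. Both have dimension $O(p^2)$, so $O(p)$ general arcs suffice. By Lemma \ref{local}$(iii)$, the off-diagonal entries of $\sigma$ are zero, and the diagonal entries have zero differential. So the diagonal entries are $p$-th powers of elements of $H^0(Y,\OO_Y(eA))$, a space of dimension $O(1)$. At the points with label $(\kappa,\lambda)$, both $\sigma_{\kappa\kappa}$ and $\sigma_{\lambda\lambda}$ equal the eigenvalue. Hence $\sigma_{\kappa\kappa}=\sigma_{\lambda\lambda}$. Therefore $\phi$ acts on $V$ as multiplication by a rational $2$-form, which is regular because $\phi$ is.

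\smallskip
\emph{Proof of $(c)$.} A symbol of degree $2p-2$ factors through the quotient of $\Sym^{2p-2}\Omega_Y$ by the multiples of $p$-th powers. This quotient is $\omega^{p-1}$. So $g_{(p-1,p-1)}$ is the matrix of an element of $H^0(\End(W_0)\otimes\omega)$, a space of dimension $O(1)$. The forms $g\mapsto\alpha g(z)\gamma$ span its dual. Hence each of $n_1$ general such forms is a combination of the others, and there is a linear relation among them with all coefficients nonzero. Now Lemma \ref{local}$(i)$ gives the claim.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $X\subseteq\PP^N$ be an integral complex projective surface of general type, and let $S_{\min}$ be the minimal model of a desingularization. If $\deg X\geq K_{S_{\min}}^2$, then $X$ supports an Ulrich sheaf.
\end{theorem}

\begin{proof}
Take markings at distinct points as in Lemma \ref{general}, and replace $b_j$ by $t_jb_j$ for $j\leq n_1$. Rescaling the $b_j$ by nonzero constants affects neither $(a)$ nor $(b)$. We keep the points fixed and perturb the pairs $(a_j,b_j)$, now among arbitrary markings, so as to achieve condition $(iii)$ of Proposition \ref{crit}.

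Let $\mathcal H$ be the space of tuples $(\phi,c_1,\dots,c_n)$, modulo those in which $\phi$ is scalar with value $c_j$ at $P_j$. Let $M_1$ be the vector space of all $(a_j,b_j)_{j\leq n_1}$, and $M_2$ that of all $(a_j,b_j)_{j>n_1}$. Define quadratic maps $\mu_1:M_1\to\mathcal H^*$ and $\mu_2:M_2\to\mathcal H^*$ by the formula
$$(\phi,c)\mapsto\sum_ja_j(\phi-c_j)b_j,$$
where $j$ runs over the corresponding range. Condition $(iii)$ reads $\mu_1+\mu_2=0$.

Denote our collection by $(u_1,u_2)\in M_1\times M_2$, and let $d\mu_1$ and $d\mu_2$ be the differentials at $u_1$ and $u_2$. By Lemma \ref{general}$(c)$ we have $\mu_1(u_1)=0$. A tuple $(\phi,c)$ annihilates the image of $d\mu_1$ exactly when $\phi$ preserves the first $n_1$ markings with eigenvalues $c_j$, and similarly for $d\mu_2$. So $d\mu_1+d\mu_2$ is surjective by Lemma \ref{general}$(b)$. By Lemma \ref{general}$(a)$ and Lemma \ref{local}$(i)$, the form $\mu_2(u_2)$ vanishes on the annihilator of the image of $d\mu_1$. Hence
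$$d\mu_1(u_0)+\mu_2(u_2)=0\quad\mbox{for some }u_0\in M_1.$$

Consider the morphism
$$\Phi:\mathbb A^1\times M_1\times M_2\to\mathcal H^*,\qquad\Phi(\varepsilon,u,u')=d\mu_1(u)+\varepsilon\mu_1(u)+\mu_2(u').$$
It vanishes at $(0,u_0,u_2)$, and its differential with respect to $(u,u')$ is surjective there. So its zero scheme is smooth over $\mathbb A^1$ at this point. Conditions $(i)$ and $(ii)$ together are open. We can therefore find a zero $(\varepsilon,u,u')$ with $\varepsilon\neq0$ such that the collection $(u_1+\varepsilon u,u')$ satisfies them.

Multiply the vectors $b_j$, $j>n_1$, of this collection by $\varepsilon$. Conditions $(i)$ and $(ii)$ persist, and the value of $\mu_1+\mu_2$ becomes
$$\mu_1(u_1+\varepsilon u)+\varepsilon\mu_2(u')=\varepsilon\,\Phi(\varepsilon,u,u')=0.$$
The theorem now follows from Proposition \ref{crit}.
\end{proof}

\begin{remark}
The sheaf we obtain has rank $wp^2$. Our proof gives no bound on $p$, so it does not estimate the smallest rank of an Ulrich sheaf.
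\end{remark}

\section{Canonical surfaces}

In this section we apply Theorem \ref{main} to embeddings that can be compared with the canonical one. The first case is that of equality in the theorem.

\begin{corollary}\label{canonical}
Let $X\subseteq\PP^N$ be a smooth complex surface with $\OO_X(1)\simeq\omega_X$. Then $X$ carries an Ulrich bundle. The same holds if $\OO_X(1)$ is numerically equivalent to $\omega_X^m$ for some $m\geq1$.
\end{corollary}

\begin{proof}
The surface is minimal of general type, and $\deg X=m^2K_X^2$. So Theorem \ref{main} provides an Ulrich sheaf. It is locally free, being a maximal Cohen-Macaulay sheaf on a smooth variety.
\end{proof}

The next criterion can be read off from a hyperplane section, without knowing the minimal model.

\begin{corollary}\label{genus}
Let $X\subseteq\PP^N$ be an integral complex surface of general type and degree $d$. Let $g$ be the geometric genus of a general hyperplane section. If $g\leq d+1$, then $X$ supports an Ulrich sheaf.
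\end{corollary}

\begin{proof}
The divisor $K_S-K_0$ is effective, and $H$ and $K_0$ are nef. By adjunction,
$$0\leq K_0\cdot H\leq K_S\cdot H=2g-2-d\leq d.$$
The Hodge index theorem gives $vd\leq(K_0\cdot H)^2\leq d^2$. Hence $d\geq v$.
\end{proof}

In characteristic zero, the homogeneous coordinate ring of a surface of general type need not have any finitely generated graded maximal Cohen-Macaulay module \cite{Ang2}. Its completion can violate Hochster's small Cohen-Macaulay conjecture, see the survey \cite{Ang3}. This does not happen in our range.

\begin{corollary}\label{mcm}
Let $X$ be as in Theorem \ref{main}. Then the homogeneous coordinate ring of $X$ has a nonzero finitely generated graded maximal Cohen-Macaulay module with a linear resolution over the polynomial ring. In particular, its completion at the vertex has a small Cohen-Macaulay module.
\end{corollary}

\begin{proof}
By \cite[Prop.~2.1]{ESW}, the module of twisted sections of an Ulrich sheaf has the stated properties. Completion preserves depth and dimension.
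\end{proof}

\begin{example}
We give one irregular canonical surface, and one surface showing that a bound on the degree is needed.
\begin{enumerate}[$(i)$]
\item Let $X$ be a smooth very ample divisor on an abelian threefold. By adjunction $\omega_X$ is very ample, and $h^1(\OO_X)=h^1(\omega_X)=3$. So the canonical embedding is special and is not arithmetically Cohen-Macaulay. It carries an Ulrich bundle by Corollary \ref{canonical}.
\item Anghel \cite{Ang1} exhibits a ball quotient with a very ample divisor $H$ such that
$$H^2=7\cdot3^9\quad\mbox{and}\quad K^2=144\cdot3^9,$$
and which has no Ulrich bundle for $H$. By Theorem \ref{main} it has an Ulrich bundle for $mH$ whenever $m\geq5$.
\end{enumerate}
By the second example, the hypothesis of Theorem \ref{main} cannot be weakened to $\deg X\geq\frac{7}{144}K_{S_{\min}}^2$. We do not know the best constant.
\end{example}

\end{document}
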